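# Coulomb repulsion can condense electrons in groups of any even size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that electrons interacting only through their Coulomb repulsion can form a condensate of charge $qe$, for any prescribed even $q$. We construct a periodic three-dimensional tight-binding model whose low-temperature Gibbs state has off-diagonal long-range order in the $q$-particle density matrix, while all density matrices of lower order stay bounded. The repulsion may be screened or unscreened. For $q=4$ this is a charge-$4e$ superconductor with no condensate of pairs. The starting point is the six-site cluster of Di Marino, Lewin and Nenna, whose energy is not convex in the number of electrons. Our unit cell is very large, and we leave open whether a realistic crystal can behave in the same way.

## 1. Introduction

In a conventional superconductor the electrons condense in pairs, and the pairs are held together by an attraction. Quantum mechanics does not dictate either feature. In this paper we construct crystals in which the only interaction is the Coulomb repulsion, and in which the electrons condense in groups of four, six, or any other even number, but in no smaller group.

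We consider spin-polarized electrons on a periodic set of sites in a torus of side $RL$. Here $R$ is the side of a cell and $L\to\infty$. The Hamiltonian is

$$H=\sum_{u,v}t_{uv}\,c_u^\dagger c_v+\frac12\sum_{u\ne v}W(u-v)(n_u-z_u)(n_v-z_v).\tag{1}$$

The matrix $t_{uv}$, which includes the on-site energies, is real, symmetric, periodic and of finite range. The $z_u\in[0,1]$ are periodic background charges. Neither depends on $L$. The repulsion is

$$W(\mathbf r)=\sum_{k\in\mathbb Z^3}\frac{e^{-\mu|\mathbf r+RLk|}}{|\mathbf r+RLk|},\qquad \frac1{RL^{3/2}}\le\mu\le\frac1R.\tag{2}$$

A fixed $\mu$ describes screening. For $\mu\le 1/(RL)$ the screening length is at least the size of the sample, and (2) is a periodization of the bare Coulomb potential.

Let $\langle\cdot\rangle$ be the expectation in the Gibbs state $\rho=e^{-\beta H}/Z$ on the full Fock space. The $m$-particle density matrix is the operator with kernel

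$$\gamma^{(m)}(u_1,\dots,u_m;v_1,\dots,v_m)=\langle c_{v_1}^\dagger\cdots c_{v_m}^\dagger c_{u_m}\cdots c_{u_1}\rangle .$$

Yang [1] characterized superconductivity by *off-diagonal long-range order*, that is, by a macroscopic eigenvalue of such a matrix. He called the smallest group of particles for which this happens the *basic group*, and argued that its charge fixes the flux quantum. We ask for which even $q$ a Coulomb system can have a basic group of $q$ electrons, in the strong sense that

$$\|\gamma^{(m)}\|\le C\quad\text{for }m<q,\qquad \|\gamma^{(q)}\|\ge cL^3.\tag{3}$$

The case $q\ge4$ is known as higher-charge superconductivity. Condensates of four fermions have been proposed in nuclear matter [2] and in striped superconductors [3]. Flux quantization with charges $4e$ and $6e$ has been reported in a kagome metal [4]. A Hubbard model for quartets was studied in [5]. Yoshida and Katsura [6] found exact states with $q$-particle order in $SU(q)$ models that contain a $q$-body hopping term. See [7] for a recent model of mobile quartets.

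Whether repulsion alone can produce a condensate is an old question even for $q=2$. It goes back to Little [8] and to Kohn and Luttinger [9], and the effect of the long-range Coulomb tail has been disputed [10]. Pairing in small repulsive clusters was found in [11]. Slagle and Kim [12] derived a superfluid boson model from a repulsive fermion model by perturbation theory. The proofs of long-range order in [13–15] use an attraction, or interaction terms that themselves move electrons.

We prove that **every even $q$ occurs for a Hamiltonian of the form (1)**. To our knowledge, (3) had not been established for the Coulomb repulsion for any $q$. For $q\ge4$ we know of no earlier proof with single-electron hopping and a two-body potential of either sign.

Our tool is the discovery of Di Marino, Lewin and Nenna [16] that six sites with suitable on-site energies prefer two or four electrons to three. Following them, we treat classical electrons first and pass to quantum electrons by separating scales. We amplify their example into a molecule whose energy is an arbitrary function of its charge over a long interval, and then couple such molecules into a crystal.

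## 2. Classical electrons on finitely many sites

### 2.1 Clusters that skip charges

A *classical system* consists of distinct points $p_a\in\mathbb R^3$, positive integer charges $Q_a$ and real on-site energies $v_a$. The energy of a configuration $\sigma_a\in\{0,1\}$ is

$$\sum_av_a\sigma_a+\sum_{a<b}\frac{Q_aQ_b\,\sigma_a\sigma_b}{|p_a-p_b|}.\tag{4}$$

The system is *electronic* if all $Q_a=1$. A *$Q$-cluster* is an electronic system with exactly two minimizers, whose electron numbers differ by $Q$. A single site with $v=0$ is a 1-cluster.

The six points of [16] are $(\pm0.7,0,0)$, $(\pm1.7,0,0)$ and $(0,\pm\sqrt{0.51},0)$. Take $v_a=-\frac12\sum_{b\neq a}|p_a-p_b|^{-1}$ and put $s_a=2\sigma_a-1$. Up to a constant, (4) is then one quarter of $\sum_{a<b}s_as_b/|p_a-p_b|$. The table gives the lowest values of this sum. It covers all configurations, up to reflection and a global change of sign.

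| Signs along the axis | Off-axis signs equal | Off-axis signs opposite |
|---|---|---|
| $++++$ | $-1.627$ | $3.142$ |
| $-++-$ | $\mathbf{-2.955}$ | $-2.525$ |
| $+++-$ | $-2.880$ | $-0.280$ |
| $++-+$ | $-1.889$ | $-1.120$ |
| $++--$ | $0.858$ | $-0.542$ |
| $+-+-$ | $-1.475$ | $-2.875$ |

The bold value requires both off-axis signs to be negative. The minimizers thus have either two electrons at $(\pm0.7,0,0)$, or four electrons at the other sites. This is a 2-cluster.

### 2.2 Heavy particles

Seen from far away, a $Q$-cluster is a site that can hold one particle of charge $Q$. The following statement is a version of the multiscale construction in [16, 17].

**Lemma 1.** *Suppose that the minimizers of a classical system are affinely independent, and that a $Q_a$-cluster exists for each $a$. Replace each site by a sufficiently small copy of its cluster. For suitable on-site energies, the minimizers of this electronic system correspond exactly to the original ones: cluster $a$ is in its larger minimizer if $\sigma_a=1$, and in its smaller one otherwise.*

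*Proof.* Shrink the clusters by a factor $\varepsilon$ and divide their on-site energies by $\varepsilon$. Moving a cluster out of its two minimizers costs at least $c/\varepsilon$, whereas the interaction between clusters stays bounded.

The remaining configurations are labelled by $\sigma$, and cluster $a$ holds $m_a+Q_a\sigma_a$ electrons. Their energy is therefore (4), plus an affine function of $\sigma$, plus $O(\varepsilon)$.

Each $\sigma_a$ is the occupation number of one site of cluster $a$. Up to a constant, we can thus add any affine function of $\sigma$ by changing on-site energies. We first remove the affine term. By affine independence, a further change of size $O(\varepsilon)$ cancels the errors on all the original minimizers. For small $\varepsilon$ the other configurations stay higher. ∎

Apply the lemma to the six points, with all charges equal to $Q$ and on-site energies $Q^2v_a$. It turns a $Q$-cluster into a $2Q$-cluster. Hence $2^k$-clusters exist for all $k$.

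### 2.3 A ladder of minimizers

**Theorem 1 (Classical ladder).** *For every $J\geq1$ there is an electronic system with $J$ distinguished sites $1,\dots,J$ and exactly $J+1$ minimizers, labelled by $n=0,\dots,J$. In the $n$-th minimizer the occupied distinguished sites are $1,\dots,n$. The number of electrons on the other sites does not depend on $n$.*

We call $1,\dots,J$ the *valence sites* and the others the *core*.

*Proof.* Let $Q$ be a large power of 2. Put valence site $j$ at $(-j,0,0)$, with charge 1 and on-site energy $-Q/(2j-\frac12)$. Put heavy sites of charge $Q$ at $(n,0,0)$, for $n=0,\dots,J$.

Suppose that exactly one heavy site $n$ is occupied. An electron at $j$ then has one-body energy

$$Q\Big(\frac1{n+j}-\frac1{2j-1/2}\Big).$$

This is negative for $j\le n$ and positive for $j>n$. For large $Q$ it dominates the repulsion between valence electrons, so the unique optimal valence configuration is $\{1,\dots,n\}$. Let $\epsilon_n=O(Q)$ be its energy, including the interaction with the heavy particle.

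Give heavy site $n$ the on-site energy $-Q^2/(2J)-\epsilon_n$. Our $J+1$ configurations now all have energy $-Q^2/(2J)$. A configuration with $k\neq1$ heavy particles has energy at least

$$\frac{k(k-2)}{2J}Q^2-O(Q)\ge-O(Q),$$

which is higher. The minimizers occupy different heavy sites, so they are affinely independent. Lemma 1 gives the result. ∎

## 3. A quantum molecule with a ladder of charges

Let $X$ be the set of sites in Theorem 1, and let $\mathfrak A$ be the algebra generated by their fermion operators.

**Theorem 2 (Quantum ladder).** *There is a Hamiltonian $h^0\ge0$ in $\mathfrak A$, the sum of the Coulomb repulsion, a real one-body term and a constant, with the following properties. It commutes with $n_1,\dots,n_J$. Its kernel has an orthonormal basis $|0\rangle,\dots,|J\rangle$, where $|n\rangle$ has valence configuration $\{1,\dots,n\}$ and a number of core electrons independent of $n$. If $\Pi$ is the projection on the kernel, then*

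$$\Pi\,c_{n-k+1}\cdots c_n\,\Pi=\kappa_{n,k}\,|n-k\rangle\langle n|,\qquad \kappa_{n,k}>0,\quad 1\le k\le n\le J.\tag{5}$$

*Proof.* Order the core sites in an open chain, and add a hopping amplitude $-s<0$ between consecutive sites. The valence configuration and the number of core electrons are conserved. In each sector, written in the ordered occupation basis, the Hamiltonian is irreducible and has non-positive off-diagonal entries. By the Perron–Frobenius theorem, each sector has a unique ground state, with strictly positive coefficients.

For small $s$, the $J+1$ sectors of Theorem 1 stay below all others, and their energies differ by $O(s)$. A change of size $O(s)$ in $v_1,\dots,v_J$ makes these energies equal. We subtract their common value.

We can write $|n\rangle=c_n^\dagger\cdots c_1^\dagger\chi_n$, with $\chi_n$ a positive core state. Comparing valence configurations gives (5), with $\kappa_{n,k}=\langle\chi_{n-k},\chi_n\rangle>0$. ∎

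Fix an even $q\geq2$ and a multiple $M$ of $q$, and take $J=2M$. Define

$$w_n=\Big(1-\frac{|n-M|}M\Big)_+,\qquad E(n)=\mathbf 1(q\nmid n)+\frac{|n-M|}{M},$$

$$D=\sum_{n=1}^{2M}w_n|n-1\rangle\langle n|,\qquad E=\sum_{n=0}^{2M}E(n)|n\rangle\langle n|.$$

By (5), there are real coefficients $y_j$ and $y_n'$ such that the operators

$$d=\sum_jy_jc_j,\qquad \mathcal P=\sum_ny'_n\,c_{n-q+1}\cdots c_n,\qquad \mathcal E=E(0)+\sum_j\big(E(j)-E(j-1)\big)n_j$$

satisfy

$$\Pi d\,\Pi=D,\qquad \Pi\mathcal P\Pi=D^q,\qquad \mathcal E\Pi=E.\tag{6}$$

Shrinking the molecule by a factor $R$, and scaling its one-body term accordingly, replaces $h^0$ by $Rh^0$. For large $R$ the low-lying energies of $Rh^0+\mathcal E$ are exactly the $E(n)$. Starting from $|M\rangle$, adding $1,\dots,q-1$ electrons costs at least 1, while adding $q$ electrons costs only $q/M$.

## 4. Condensation in the crystal

Let $\Lambda=(\mathbb Z/L\mathbb Z)^3$, with $L\equiv2\pmod 4$ and $L\ge6$. A cell $x\in\Lambda$ is even or odd according to the parity of $|x|=x_1+x_2+x_3$. It contains the sites $u=(x,a)$, $a\in X$, placed at

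$$Rx+R^{-1}\operatorname{diag}\big((-1)^{x_1},(-1)^{x_2},(-1)^{x_3}\big)p_a .$$

Neighbouring cells are thus mirror images of each other.

Even cells carry our molecule, and odd cells carry its particle-hole conjugate. For $A\in\mathfrak A$, we define $A_x$ through the linear $*$-isomorphism $c_a\mapsto c_{x,a}$ if $x$ is even, and through the antilinear one $c_a\mapsto ic_{x,a}^\dagger$ if $x$ is odd.

Put $z_a=\langle M|n_a|M\rangle$ and $\varrho_a=n_a-z_a$. The background charge at $(x,a)$ is $z_a$ in even cells and $1-z_a$ in odd cells. Then

$$\varrho_u:=n_u-z_u=(-1)^{|x|}(\varrho_a)_x .$$

Electrons hop between the valence sites of neighbouring cells, with flux $\pi$ through each plaquette. Let

$$\psi_x=\sum_jy_jc_{x,j},\qquad V_{xy}=\psi_x^\dagger\psi_y+\psi_y^\dagger\psi_x,\qquad \eta_\nu(x)=(-1)^{x_1+\dots+x_{\nu-1}}.$$

Our Hamiltonian is

$$H=\sum_xh_x+t\sum_x\sum_{\nu=1}^3\eta_\nu(x)V_{x,x+e_\nu}+\frac12{\sum_{u,v}}'\,W(u-v)\varrho_u\varrho_v,\tag{7}$$

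where $t>0$, the primed sum runs over sites in different cells, and

$$h=Rh^0+\mathcal E+\sum_{a<b}\Big(W\Big(\frac{p_a-p_b}R\Big)-\frac R{|p_a-p_b|}\Big)\varrho_a\varrho_b.\tag{8}$$

The last term converts the repulsion inside a molecule into $W$. Up to a constant, (7) is of the form (1), with period $2R$ and with $t_{uv}$ independent of $L$ and $\mu$.

**Theorem 3 (Condensate of charge $q$).** *For every even $q\ge2$ one can choose $t,M,R$ and positive constants $\beta_0,L_0,c,C$ such that (3) holds for all $\beta\ge\beta_0$, all $L\ge L_0$ with $L\equiv2\pmod4$, and all $\mu$ in (2). More precisely, for $m<q$,*

$$|\gamma^{(m)}(u_1,\dots,u_m;v_1,\dots,v_m)|\le C\sum_{\pi\in S_m}\prod_{i=1}^m2^{-\operatorname{dist}(u_i,v_{\pi(i)})/m},\tag{9}$$

*where $\operatorname{dist}$ is the graph distance between cells. Moreover, let $F_x=\mathcal P_x$ for even $x$ and $F_x=\mathcal P_x^\dagger$ for odd $x$. Each $F_x$ is a linear combination of products of $q$ annihilation operators, and*

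$$\frac1{|\Lambda|^2}\sum_{x,y}\langle F_x^\dagger F_y\rangle\ge\frac13.\tag{10}$$

The first bound in (3) follows from (9) by the Schur test. The second follows from (10), because the coefficients of $\sum_xF_x$ have squared $\ell^2$ norm proportional to $|\Lambda|$. Letting $\beta\to\infty$ gives the same bounds at zero temperature.

The mechanism is as follows. For small $t$, a charge that is not a multiple of $q$ is too expensive to travel far. For large $M$, the operator $D^q$ almost commutes with $H$ and behaves like a classical phase, which can order in three dimensions. The reduced model resembles the arrays of superconducting islands in [18], except that our islands are finite Coulomb systems. The proof is in Appendices A and B.

The order is caused by the repulsion: without it the state is quasi-free, and $\|\gamma^{(m)}\|\le m!$ for every $m$. The core acts as a polarizable medium in the sense of Little [8]. We do not fix its number of electrons by hand. The energy selects that number, and this is where the non-convexity of [16] is used.

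## 5. Conclusion

Starting from a cluster whose energy is not convex in the number of electrons, we have built lattice Coulomb systems whose basic group has any prescribed even size. The result concerns density matrices, and we have not studied the response to a magnetic field. Our electrons are spin-polarized, and the hopping amplitudes and on-site energies are chosen freely. It remains open whether the same phenomenon occurs for the Schrödinger operator of a crystal of nuclei.

## Appendix A. Reflection positivity

Reflection positivity for fermions with flux $\pi$ is due to Lieb [19]; see also [20, 21, 15]. Its validity for the Coulomb potential, and the chessboard argument, are in [22]. We prove the versions that we need. An operator is called even or odd according to its fermion parity.

### A.1 Reflections

Fix a direction $\nu$ and an integer $j$. Let $r$ be the reflection $x_\nu\mapsto2j+1-x_\nu$. Put $\Lambda_-=\{j<x_\nu\le j+L/2\}$, and let $\partial\Lambda_-$ consist of its two outer layers. On sites, $r(x,a)=(rx,a)$ is a Euclidean reflection.

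Define an antilinear $*$-isomorphism from the algebra of $\Lambda_-$ to that of $r\Lambda_-$ by

$$\theta(c_{x,a})=i\zeta(x)c^\dagger_{rx,a},\qquad\zeta(x)=(-1)^{j+x_1+\dots+x_\nu}.$$

Then $\theta(A_x)=A_{rx}$ for even $A$, and $\theta(A_x)=\pm A_{rx}$ for odd $A$. In particular $\theta(\varrho_u)=-\varrho_{ru}$.

For a bond inside $\Lambda_-$ we have $\theta(V_{xy})=-\zeta(x)\zeta(y)V_{rx,ry}$. If the direction of the bond is at most $\nu$, then $\zeta(x)\zeta(y)=-1$ and the mirror bond has the same $\eta$. Otherwise $\zeta(x)\zeta(y)=1$ and the mirror bond has the opposite $\eta$. Thus $\theta$ maps the terms of (7) inside $\Lambda_-$ onto those inside $r\Lambda_-$.

Since $L/2$ is odd, $\zeta=-\eta_\nu$ on both layers of $\partial\Lambda_-$. A crossing bond therefore contributes

$$t\eta_\nu(x)V_{x,rx}=-it\big(d_x\theta(d_x)+d_x^\dagger\theta(d_x^\dagger)\big).$$

The crossing repulsion is $-\sum W(u-rv)\varrho_u\theta(\varrho_v)$, summed over sites $u,v$ of $\Lambda_-$. Let $\zeta_u\in(0,RL/2)$ be the height of $u$ above the reflection plane. A Fourier series in the two transverse variables gives

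$$W(u-rv)=\frac{2\pi}{(RL)^2}\sum_ke^{ik\cdot(u-v)}\,\frac{\cosh\omega_k(RL/2-\zeta_u-\zeta_v)}{\omega_k\sinh(\omega_kRL/2)},\qquad\omega_k=\sqrt{k^2+\mu^2}.$$

Splitting the hyperbolic cosine into two exponentials shows that this real symmetric matrix is positive semidefinite. The crossing repulsion is thus $-\sum_\alpha C_\alpha\theta(C_\alpha)$, where the $C_\alpha$ are real linear combinations of the $\varrho_u$.

### A.2 Traces as scalar products

We will need to modify the Hamiltonian cell by cell. Divide $[0,\beta]$ into $K$ intervals of length $\tau$. A *decoration* of a cell consists of:

- even self-adjoint elements of $\mathfrak A$ that replace $h$ and the $\varrho_a$ in (7);
- an even or odd element $A\in\mathfrak A$;
- for each $k=1,\dots,K$, a pair $(\lambda_k,O_k)$ with $\lambda_k$ real and $O_k\in\mathfrak A$ even.

The default values are $h$, $\varrho_a$, $A=\mathbf1$ and $(1,\mathbf1)$. Given decorations $\xi=(\xi_x)$, let $H_k$ be the modified Hamiltonian with $V_{xy}$ multiplied by $\lambda_{k,x}\lambda_{k,y}$. Put

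$$\mathcal Z(\xi)=\operatorname{Tr}\Big(\prod_xA_x\;S_1\cdots S_K\Big),\qquad S_k=\Big(\prod_xO_{k,x}\Big)e^{-\tau H_k}.$$

The order of the $A_x$ only affects the sign. We also allow each pair $(\lambda_k,O_k)$ to be replaced by a formal real linear combination of pairs, and extend $\mathcal Z$ multilinearly.

Let $\xi^-$ and $\xi^+$ be the $r$-symmetric families that agree with $\xi$ on $\Lambda_-$ and on $r\Lambda_-$, respectively. By A.1, the decorated Hamiltonian has at each time the form

$$H_-+\theta(H_-')-\sum_{\alpha\in I_1}iC_\alpha\theta(C'_\alpha)-\sum_{\alpha\in I_0}C_\alpha\theta(C'_\alpha).\tag{11}$$

Unprimed operators are built from $\xi^-$ and primed ones from $\xi^+$. The $C_\alpha$ with $\alpha\in I_1$ are the odd operators $\sqrt t\lambda_{k,x}d_x$ and $\sqrt t\lambda_{k,x}d_x^\dagger$, for $x\in\partial\Lambda_-$. Those with $\alpha\in I_0$ are even.

Let $Y=A_1(s_1)\cdots A_n(s_n)$ be a formal product of even or odd operators labelled by times. We define the operator $[Y]_H$ as follows. Sort the factors by decreasing time, keeping the order of ties. Insert the imaginary-time propagators of $H$ in the gaps between $\beta$ and $0$. Finally, multiply by the sign of the permutation of the odd factors. The definition extends to sums and time integrals. For the undecorated Hamiltonian, $Z^{-1}\operatorname{Tr}[Y]_H$ is the usual time-ordered expectation $\langle\mathcal TY\rangle$, with $A(s)=e^{sH}Ae^{-sH}$.

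Let $\mathfrak F$ be the tensor product of the fermionic Fock space over $L^2(I_1\times[0,\beta])$ and the bosonic one over $L^2(I_0\times[0,\beta])$. For $Y$ supported in $\Lambda_-$, define $\Psi[Y]\in\mathfrak F$ by the components

$$\Psi[Y]_{m,n}=\frac1{\sqrt{m!\,n!}}\operatorname{Tr}_-\big[Y\,C_{\alpha_1}(s_1)\cdots C_{\alpha_{m+n}}(s_{m+n})\big]_{H_-}.$$

The first $m$ indices belong to $I_1$ and the others to $I_0$. The trace is over the Fock space of $\Lambda_-$. In a fixed volume these traces grow at most exponentially in $m+n$, so the vector has finite norm. Define $\Psi'$ in the same way with primed operators. We claim that, for $Y$ and $Y'$ of definite parity,

$$\operatorname{Tr}[Y\theta(Y')]_H=\epsilon\,\langle\Psi'[Y'],\Psi[Y]\rangle,\qquad \epsilon=\begin{cases}1&Y\text{ even},\\-i&Y\text{ odd}.\end{cases}\tag{12}$$

To see this, expand in the crossing terms of (11). In a term with $m$ insertions from $I_1$, move all reflected factors to the right. This produces the coefficient $i^m(-1)^{m(m-1)/2}=i^{m^2}$, multiplied by $(-1)^m$ if $Y'$ is odd. We then use

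$$\operatorname{Tr}(U\theta(U'))=\operatorname{Tr}_-U\;\overline{\operatorname{Tr}_-U'}.$$

The result vanishes unless $m$, $Y$ and $Y'$ have the same parity, in which case the coefficient is $\epsilon$. This proves (12).

The fermionic annihilation operators of $\mathfrak F$ act by inserting a factor. For real $g$ and $\alpha\in I_1$,

$$\mathsf a_\alpha(g)\Psi[Y]=\Psi\Big[Y\int g(s)C_\alpha(s)\,ds\Big].\tag{13}$$

### A.3 The chessboard estimate

**Lemma 2.** *Let $\Phi\ge0$ be a function of families $\xi=(\xi_x)$ with values in a finite set. Suppose that $\Phi(\xi)^2\le\Phi(\xi^-)\Phi(\xi^+)$ for every reflection, and that $\Phi\le1$ on constant families. Then $\Phi\le1$.*

*Proof.* If $\xi$ is a maximizer, so are $\xi^\pm$. Reflecting at the end of a run of $k$ identical layers produces a run of $\min(2k,L)$ identical layers. Repeating this in each direction gives a constant maximizer. ∎

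By (12) and the Cauchy–Schwarz inequality, $|\mathcal Z(\xi)|^2\le|\mathcal Z(\xi^-)||\mathcal Z(\xi^+)|$. Suppose that placing the decoration $\xi_x$ in every cell gives $|\mathcal Z|\le\omega(\xi_x)^{|\Lambda|}Z$, with $\omega>0$. Lemma 2, applied to $|\mathcal Z(\xi)|/(Z\prod_x\omega(\xi_x))$, then yields

$$|\mathcal Z(\xi)|\le Z\prod_x\omega(\xi_x).\tag{14}$$

The default decoration has $\omega=1$.

## Appendix B. Proof of Theorem 3

We choose $t\le1/(200q)$ in B.2. In B.4 we choose a time step $\delta\le1$, then an integer $\ell\ge2$, and then $M\ge20q^2$. This fixes the molecule. We take

$$\beta_0=\max\{|X|/t,\;2q\ell\delta,\;100\},$$

and choose $R$ last.

In this appendix $C$ depends only on $q$, while $C_M$ may depend on all parameters chosen before $R$. We write $o(1)$ for a quantity that tends to zero as $R\to\infty$, uniformly in $L$, $\mu$, $\beta\ge\beta_0$ and the cells involved. We put

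$$\Pi^\perp=1-\Pi,\qquad P=D^q+(D^\dagger)^q.$$

### B.1 Local estimates

We start with a stability bound. Multiply each $V_{xy}$ in (7) by a real number of modulus at most $\kappa$. Replace the $\varrho_u$ in the last sum by even self-adjoint operators of the same cell, with a fixed bound on their norms. For $R$ large, depending on this bound and on $\kappa$, the resulting Hamiltonian satisfies

$$\widetilde H\ge\sum_x\big(E_x+\sqrt R\,\Pi_x^\perp\big)-(9\kappa+1)t|\Lambda|.\tag{15}$$

We check the three terms of (7) in turn.

- For $|\mathbf r|\leq R$, the terms $k\ne0$ in (2) sum to at most $C/(RL)+C/(\mu^2R^3L^3)\le C/R$. The last term in (8) is therefore $o(1)$. Hence $h\ge E+C_M^{-1}R\,\Pi^\perp-o(1)$.
- By (6), the compression of $V_{xy}$ to the range of $\Pi_x\Pi_y$ has norm at most 2. The Cauchy–Schwarz inequality gives $\pm V_{xy}\le3+C_M(\Pi_x^\perp+\Pi_y^\perp)$.
- Write $W=W_1+W_2$, where $W_2$ is (2) with $\mu=1/R$. The function $W_1$ has non-negative Fourier coefficients, and $|W_1|\le W_1(0)\le C/R$. Its entries within cells, and the entries of $W_2$ between different cells, have row sums at most $C_M/R$. The matrix in the primed sum is thus at least $-C_M/R$, and that sum is at least $-o(1)|\Lambda|$.

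This proves (15). The state with every molecule in $|M\rangle$ has energy $o(1)|\Lambda|$, since its hopping energy and mean charges vanish. Together with the choice of $\beta_0$, this gives

$$Z\ge e^{-\beta t|\Lambda|},\qquad \operatorname{Tr}\mathbf 1\le e^{\beta t|\Lambda|}.\tag{16}$$

For an operator $A$, let $e(A)=\langle A^\dagger[H,A]\rangle+\langle A[H,A^\dagger]\rangle$. We write $\|\cdot\|_p$ for the Schatten norms.

**Lemma 3.** *For every cell $x$:*

1. *$\langle E_x\rangle\le12t$ and $\langle\Pi_x^\perp\rangle=o(1)$.*
2. *$\|\Pi_x^\perp\rho^{s/\beta}\|_{\beta/s}=o(1)$ for each fixed $s\in(0,1]$.*
3. *$e(D_x^j)\le C+o(1)$ for $1\le j\le q$, and $e(P_x)\le C/M+o(1)$.*

*Proof.* (1) Decorate cell $x$ by replacing $h$ with $h-E-\sqrt R\,\Pi^\perp$. By (15) and (16) we may take $\omega=e^{12\beta t}$. Hence (14) gives

$$\operatorname{Tr}e^{-\beta(H-E_x-\sqrt R\,\Pi_x^\perp)}\le e^{12\beta t}Z.\tag{17}$$

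The Peierls–Bogoliubov inequality yields $\langle E_x\rangle+\sqrt R\langle\Pi_x^\perp\rangle\le12t$.

(2) The Trotter formula and Hölder's inequality imply $\|e^A\|_p\le\|e^{\operatorname{Re}A}\|_p$. By (17) and monotonicity of the trace, we have for complex $|z|\le\sqrt R$

$$\|e^{-2s(H-z\Pi_x^\perp)}\|_{\beta/2s}\le CZ^{2s/\beta}.$$

Cauchy's estimate for the derivative at $z=0$ gives

$$\Big\|\frac1{2s}\int_0^{2s}\rho^{(2s-s')/\beta}\,\Pi_x^\perp\,\rho^{s'/\beta}\,ds'\Big\|_{\beta/2s}\le\frac C{s\sqrt R}.$$

We now compare geometric and logarithmic means, as in [23]. In an eigenbasis of $H$, one obtains $\rho^{s/\beta}\Pi_x^\perp\rho^{s/\beta}$ from this operator by multiplying each entry by $s\Omega/\sinh(s\Omega)$, where $\Omega$ is the energy difference. This factor is the Fourier transform of a probability density. The operation is therefore an average of unitary conjugations, and

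$$\|\Pi_x^\perp\rho^{s/\beta}\|^2_{\beta/s}=\|\rho^{s/\beta}\Pi_x^\perp\rho^{s/\beta}\|_{\beta/2s}\le \frac{C}{s\sqrt R}.$$

(3) For $u=(x,a)$, let $\varphi_u=\sum_vW(u-v)\varrho_v$, summed over sites outside cell $x$. Fix an even self-adjoint $O\in\mathfrak A$ and a real $\lambda\neq0$. Replacing $\varrho_a$ by $\varrho_a+\lambda O$ in cell $x$ adds $\pm\lambda O_x\varphi_u$ to $H$. The argument of (1), with both signs of $\lambda$, gives $|\langle O_x\varphi_u\rangle|\le12t/|\lambda|$ for large $R$. Since $\lambda$ is arbitrary, $\langle O_x\varphi_u\rangle=o(1)$. By linearity this holds for every fixed even $O$.

Let $A$ be $D^j$, its adjoint, or $P$. The primed sum in (7) contributes $\sum_u\langle A_x^\dagger[\varrho_u,A_x]\varphi_u\rangle=o(1)$ to $\langle A_x^\dagger[H,A_x]\rangle$. The operator $A$ commutes with $Rh^0$, and the last term of (8) is $o(1)$. By (1), we may compress each of the six adjacent hopping terms with $\Pi_x\Pi_y$, at a cost $o(1)$. This replaces $d$ by $D$.

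The bound for $D^j$ now follows from $\|D\|\le1$ and $\|E\|\le2$. The operator $P_x$ is even, so it commutes with the operators of other cells. The bound for $P$ thus follows from

$$\|[E,D^q]\|\le q/M,\qquad\|[D,D^\dagger]\|\le2/M.\qquad∎$$

### B.2 No order for $m<q$

We combine a Peierls argument in space-time with the chessboard estimate, in the manner of [24]. Put $\varepsilon=2^{-17}$, $\tau_0=\log(4/\varepsilon)$ and $b=1+4/\varepsilon$. Choose $K\ge3$ so that $\tau=\beta/K\in[\tau_0,2\tau_0]$. We fix $t\le1/(200q)$ so small that

$$e^{2\tau_0(9b^2+3)t}\le2.$$

Let $G$ be the projection on the states in which the integer $\sum_a\varrho_a$ is divisible by $q$. On each *block* $(x,k)\in\Lambda\times\mathbb Z/K\mathbb Z$, we split the default pair as $(1,\mathbf1)=\text{good}+\text{bad}$, where

$$\text{good}=(0,G),\qquad\text{bad}=\big[(1,\mathbf1)-(0,\mathbf1)\big]+(0,\mathbf 1-G).$$

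**Bad blocks have small weight.** We estimate $S_k$ when all cells carry the same pair at time $k$. For the default pair, $\|S_k\|_K=Z^{1/K}$. For the good pair, (15) gives $\|S_k\|\le e^{\tau t|\Lambda|}$.

For the bad pair, expand over the set $\Lambda'$ of cells in which the square bracket is chosen. The other cells have $\lambda_x=0$, so their projections $1-G_x$ commute with the Hamiltonian. Each of them costs energy, because

$$E_x+\sqrt R\,\Pi_x^\perp\ge1-G_x.$$

For each $x\in\Lambda'$, apply in the variable $\lambda_x$ the Cauchy estimate

$$\|g(1)-g(0)\|\le(b-1)^{-1}\sup_{|\lambda|=b}\|g(\lambda)\|.$$

With these complex values, the self-adjoint part of the Hamiltonian satisfies (15) with $\kappa=b^2$. Summing over $\Lambda'$ gives

$$\|S_k\|\le e^{\tau(9b^2+1)t|\Lambda|}\big((b-1)^{-1}+e^{-\tau}\big)^{|\Lambda|}.$$

By (16), the ratio $\|S_k\|_K/Z^{1/K}$ is thus at most $2^{|\Lambda|}$ for the good pair and $\varepsilon^{|\Lambda|}$ for the bad pair. Hölder's inequality and (14) show that, whenever all $\|A_x\|\le1$,

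$$|\mathcal Z(\xi)|\le Z\,2^{\#\text{good blocks}}\,\varepsilon^{\#\text{bad blocks}}.\tag{18}$$

**Expansion.** The monomial $\mathcal O$ that defines $\gamma^{(m)}$ is, up to a sign, a product of operators $A_x$ of norm at most 1 on at most $2m$ cells. For these cells, call $(x,1)$ and $(x,K)$ *roots*. Each block has eight neighbours, six in space and two in time.

Expand all blocks other than the roots into good and bad. Let $\mathcal C$ consist of the roots and of the bad blocks connected to them through bad blocks. For fixed $\mathcal C$, the blocks adjacent to $\mathcal C$ are good, and the remaining ones sum back to the default pair. If $|\mathcal C|=n$, the contribution of $\mathcal C$ to $\gamma^{(m)}$ is at most $2^{8n}\varepsilon^{n-4m}$, by (18). There are at most $2^{8n}$ such sets, since exploring $\mathcal C$ from the roots takes at most $8n$ binary decisions.

**A selection rule.** Let $\mathcal C'$ be a connected component of $\mathcal C$, and put

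$$\Theta_k=\exp\Big(\frac{2\pi i}q\sum_{x:(x,k)\in\mathcal C'}\ \sum_{u\text{ in cell }x}\varrho_u\Big).$$

The good blocks around $\mathcal C'$ cut all hopping out of it, so $\Theta_k$ commutes with $S_k$. The operators $\Theta_k$ and $\Theta_{k+1}$ differ only in cells that are good at one of the two times, where the extra factor acts as 1. Hence

$$\Theta_1S_1\cdots S_K=S_1\cdots S_K\Theta_K,$$

and we may replace $\mathcal O$ by $\Theta_K\mathcal O\Theta_1^{-1}$ in the trace.

The cells in which $\Theta_K$ and $\Theta_1$ differ carry no factor of $\mathcal O$ and are good at time $1$ or $K$. They again contribute 1. The trace therefore equals itself times $e^{2\pi ij/q}$, where $j$ is the net number of electrons that $\mathcal O$ creates at the roots of $\mathcal C'$. Since $|j|\le m<q$, the trace vanishes unless $j=0$.

For a contributing $\mathcal C$, there is thus a permutation $\pi$ such that $u_i$ and $v_{\pi(i)}$ have their roots in the same component for every $i$. This forces

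$$n\ge\frac1m\sum_i\operatorname{dist}(u_i,v_{\pi(i)}).$$

Summing $2^{16n}\varepsilon^{n-4m}=\varepsilon^{-4m}2^{-n}$ over these $n$ proves (9).

### B.3 An infrared bound

The infrared bounds of [25, 26, 15] complete a square in a term of the Hamiltonian that couples the order parameters of neighbouring sites. There is no such term in (7). We use (13) instead, with $q$ electron operators placed at slightly different times.

For $1\le k\le\ell$ and $1\le j\le q$, let $I_{k,j}=[(kq-j)\delta,(kq-j+1)\delta]$. Write $A(I)=\delta^{-1}\int_IA(s)\,ds$, and define

$$B_x=\frac1\ell\sum_{k=1}^\ell\Big(d_x(I_{k,1})\cdots d_x(I_{k,q})+d_x^\dagger(I_{k,1})\cdots d_x^\dagger(I_{k,q})\Big),\qquad\Gamma_{xy}=\operatorname{Re}\langle\mathcal TB_xB_y\rangle .$$

Since $q$ is even, $\Gamma$ is symmetric and $\theta(B_x)=B_{rx}$.

**Lemma 4.** *With $\kappa_0=2\ell^{-1}(t\delta)^{-q}$, we have*

$$\frac1{|\Lambda|}\sum_x\Gamma_{xx}-\frac1{|\Lambda|^2}\sum_{x,y}\Gamma_{xy}\le C\kappa_0.\tag{19}$$

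*Proof.* Let $\Delta$ be the graph Laplacian of $\Lambda$, and put $\mathcal G(f)=\langle\Delta f,\Gamma\Delta f\rangle$ for real $f$. Fix a reflection. Set $g_x=f_x-f_{rx}$ on $\partial\Lambda_-$, and

$$Y_\pm=\sum_{x\in\Lambda_-}(-\Delta f^\pm)_xB_x,\qquad Y_0=\sum_{x\in\partial\Lambda_-}g_xB_x .$$

Then

$$\sum_x(-\Delta f)_xB_x=Y_-+Y_0+\theta(Y_+-Y_0).$$

The corresponding sum for $f^\pm$ is $Y_\pm+\theta(Y_\pm)$.

By (13), there is an operator $\mathcal Q$ on $\mathfrak F$ such that $\Psi[YY_0]=\mathcal Q\Psi[Y]$ for all $Y$. For each $x\in\partial\Lambda_-$ it contains $2\ell$ products of $q$ normalized annihilation operators, each with coefficient $g_x\ell^{-1}(t\delta)^{-q/2}$. Different products are even and involve orthogonal modes, so they commute with each other and with each other's adjoints. Each has norm 1. Therefore

$$[\mathcal Q,\mathcal Q^\dagger]\le\kappa_0\sum_xg_x^2.\tag{20}$$

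Let $\phi=Z^{-1/2}\Psi[1]$, which is a unit vector, and let $\chi=Z^{-1/2}\Psi[Y_--Y_+]$. Expanding the squares with (12), we find

$$\begin{aligned}\mathcal G(f)-\frac{\mathcal G(f^-)+\mathcal G(f^+)}2&=-\|\chi\|^2+2\operatorname{Re}\langle\mathcal Q^\dagger\phi-\mathcal Q\phi,\chi\rangle+2\operatorname{Re}\langle\mathcal Q^\dagger\phi,\mathcal Q\phi\rangle-2\|\mathcal Q\phi\|^2\\&\le\|\mathcal Q^\dagger\phi\|^2-\|\mathcal Q\phi\|^2\\&\le\kappa_0\sum_xg_x^2 .\end{aligned}$$

In the second line we maximized over $\chi$, and in the third we used (20).

We also have $\sum_xg_x^2=\|\nabla f\|^2-\frac12\|\nabla f^-\|^2-\frac12\|\nabla f^+\|^2$. Lemma 2 thus applies to $\Phi(f)=\exp(\mathcal G(f)-\kappa_0\|\nabla f\|^2)$, on functions with values in any finite set. It gives $\mathcal G(f)\le\kappa_0\|\nabla f\|^2$.

For a normalized real eigenvector $f$ of $-\Delta$ with eigenvalue $\lambda>0$, this means $\langle f,\Gamma f\rangle\le\kappa_0/\lambda$. In three dimensions the sum of $1/\lambda$ over the nonzero eigenvalues is at most $C|\Lambda|$. This proves (19). ∎

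### B.4 Order for $m=q$

We first record two consequences of the spectral representation. For any $A$, the function $g(s)=\langle A^\dagger(s)A\rangle$ is convex on $[0,\beta]$, and $g'(\beta)-g'(0)=e(A)$. Hence, for $2s\le\beta$,

$$\|(A(-s)-A)\rho^{1/2}\|_2^2=g(2s)-2g(s)+g(0)\le s\,e(A).\tag{21}$$

If $A$ is self-adjoint, then also $g(\beta-s)=g(s)$, so that

$$\langle A^2\rangle-\tfrac s2\,e(A)\le\langle A(s)A\rangle\le\langle A^2\rangle.\tag{22}$$

The matrix $\Gamma$ is an average of correlations of $2q$ operators, at times in $[0,q\ell\delta]\subset[0,\beta/2]$. By Hölder's inequality, each correlation is bounded by the product of the norms. We simplify these correlations in two steps.

**Replacing $d$ by $D$.** Fix $s\in(0,1]$. The region in which two times are closer than $s$ contributes at most $C_Ms$. Outside this region we use

$$d-D=\Pi^\perp d+\Pi d\,\Pi^\perp.$$

Every error term has a factor $\Pi^\perp$ next to a power of $\rho$ with exponent at least $s/\beta$. It is $o(1)$ by Hölder's inequality and Lemma 3(2). Since $s$ is arbitrary, the replacement changes $\Gamma_{xy}$ by $o(1)$. After the replacement, the terms in which $B_x$ and $B_y$ have the same index $k$ contribute at most $4/\ell$.

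**Merging the times.** In the other terms, one group of $q$ operators is entirely later than the other. Move the earliest operator up to the time of the next one, a distance $s\le2\delta$. All times lie in an interval of length $\beta/2$, so Hölder's inequality bounds the error by $\|(A(-s)-A)\rho^{1/2}\|_2$, where $A$ is the operator moved. By (21) and Lemma 3(3), this is at most $C\sqrt\delta+o(1)$.

Next move the product of these two operators to the time of the third, and continue until the earlier group sits at one time. Taking adjoints, we merge the later group in the same way, starting from its latest operator. We obtain

$$\Big|\Gamma_{xy}-\int\operatorname{Re}\langle P_x(s)P_y\rangle\,d\mathfrak m(s)\Big|\le C\big(\sqrt\delta+\ell^{-1}\big)+o(1),\tag{23}$$

where $\mathfrak m$ is a probability measure on $[0,q\ell\delta]$ that does not depend on $x,y$. We have used that $\operatorname{Re}\langle P_x(s)P_y\rangle$ is symmetric in $x$ and $y$.

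**The local moment.** On $|n\rangle$, each of $(D^\dagger)^qD^q$ and $D^q(D^\dagger)^q$ is a product of $2q$ numbers $w_j\in[0,1]$ with $|j-n|\le q$. Such a product is at least $1-2qE(n)-2q^2/M$. Conservation of the particle number and Lemma 3(1) give, for large $R$,

$$\langle P_x^2\rangle\ge2\big(1-24qt-2q^2/M\big)-o(1)\ge\tfrac32.\tag{24}$$

**End of the proof.** Insert (23) into (19). Apply the lower bound in (22) to $P_x$, and the upper bound to $|\Lambda|^{-1}\sum_xP_x$. With (24) and Lemma 3(3), we get

$$\frac1{|\Lambda|^2}\sum_{x,y}\langle P_xP_y\rangle\ge\frac32-C\Big(\sqrt\delta+\frac1\ell+\frac1{\ell(t\delta)^q}+\frac{\ell\delta}M\Big)-o(1).$$

Choose $\delta$ small, then $\ell$ large, then $M$ large, so that the right side is at least $\frac54-o(1)$.

It remains to return to electron operators. By (6), $\widetilde P_x=F_x+F_x^\dagger$ satisfies $\Pi_x\widetilde P_x\Pi_x=P_x$. Lemma 3(1) therefore gives

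$$\langle\widetilde P_x\widetilde P_y\rangle=\langle P_xP_y\rangle+o(1)\quad(x\neq y),\qquad\langle\widetilde P_x^2\rangle\ge\langle P_x^2\rangle-o(1).$$

Let $F=|\Lambda|^{-1}\sum_xF_x$, and fix $R$ large enough for all the preceding estimates. Then

$$1\le\langle(F+F^\dagger)^2\rangle=2\langle F^\dagger F\rangle+\langle[F,F^\dagger]\rangle\le2\langle F^\dagger F\rangle+C_M/|\Lambda|.$$

For $L$ large this gives (10), and the proof of Theorem 3 is complete. ∎
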